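# Arnold diffusion in Klein–Gordon lattices with their natural couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weakly coupled oscillators on $\mathbb Z^d$ whose on-site potential has a homoclinic loop. The coupling is any even nearest-neighbour pair potential with $V''(0)\ne0$; this includes the standard $\phi^4$ and pendulum lattices. We prove two theorems for every small coupling constant $\varepsilon$. First, there are localized solutions that emanate from a breather and carry its energy along any prescribed infinite path, at speed of order $\varepsilon/\log(1/\varepsilon)$. Second, in a fixed energy range, every evolution of the energy profile that obeys the continuity equation with currents below a threshold of that order is followed by a true solution. The error is $O(\varepsilon)$, uniformly on the whole lattice and for all positive time.

## 1. Introduction and results

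Let $X=\mathbb R$ or $\mathbb R/2\pi\mathbb Z$, let $W,V\in C^\infty(X)$, and consider
$$\ddot q_n+W'(q_n)=\varepsilon\sum_{m\sim n}V'(q_m-q_n),\qquad n\in\mathbb Z^d,\tag{1}$$
where $m\sim n$ means that $m$ and $n$ are nearest neighbours. We assume:

* $W(0)=W'(0)=0$ and $W''(0)=-1$, and $\ddot q+W'(q)=0$ has a solution $\gamma\not\equiv0$ homoclinic to the saddle $0$.
* $V$ is even, $V(0)=0$ and $V''(0)\ne0$.

The standard examples are the **$\phi^4$ lattice** ($W=q^4/4-q^2/2$, $V=q^2/2$) and the **pendulum lattice** ($W=\cos q-1$, $V=1-\cos q$).

### Previous results

Blazevski and de la Llave [BL] constructed stable and unstable manifolds for the localized whiskered tori [FLS] of such lattices. Their aim was to carry out Arnold's diffusion programme [A] there, and they left the global behaviour of these manifolds open. The best results I know in this direction are the following.

* Kaloshin, Levi and Saprykina [KLS] moved energy along any path in a finite ring of pendula, with polynomial time estimates. Their coupling is a three-site interaction made of $\varepsilon$-dependent bump functions. Huang [H] treated a specially chosen analytic three-site coupling.
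* Giuliani and Guardia [GG] moved energy along any path in $\mathbb Z^d$, for suitably constructed couplings, which may have long range. They obtain no time estimates.

In all three papers the coupling is designed to leave certain finite-dimensional subspaces invariant, and essentially one or two sites carry energy at a time. Giuliani and Guardia [GG, §1.2] predict diffusion for generic nearest-neighbour interactions "and in particular also for physical models such as discrete Klein-Gordon equations". We prove this for the class (1), with time estimates, and also with infinitely many sites exchanging energy at once.

### Statements

Write $z_n=(q_n,p_n)$ with $p_n=\dot q_n$. Let $|z|$ be the distance from the saddle, and use the $\ell^1$ distance on $\mathbb Z^d$. The local energies and currents are
$$e_n=\tfrac12p_n^2+W(q_n)+\tfrac\varepsilon2\sum_{m\sim n}V(q_m-q_n),\qquad j_{nm}=-\tfrac\varepsilon2V'(q_m-q_n)(p_n+p_m).$$
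They satisfy $\dot e_n=-\sum_{m\sim n}j_{nm}$.

Fix a sign $\nu=\pm1$ and a continuous family $\mathcal O_E$, $0<E<E_{\max}$, of periodic orbits of the uncoupled oscillator with energy $\nu E$. We require that as $E\to0$ it converges to the union of the saddle, the loop $\gamma$, and possibly a second homoclinic loop. Such a family always exists on at least one side of $\gamma$.

Let $q(t;z)$ be the uncoupled motion starting at $z$, and define the Melnikov potential
$$P(z)=\int_{\mathbb R}U(q(t;z),\gamma(t))\,dt,\qquad U(q,q')=V(q-q')-V(q)-V(q').$$
Call $E$ **admissible** if $P|_{\mathcal O_{E'}}$ has a nondegenerate critical point for every $E'\in(0,E]$.

**Proposition 1.** *The admissible values form a nonempty open interval $(0,E_{\rm adm})$. For the $\phi^4$ lattice, all $\nu E\in(-\frac14,0)\cup(0,\infty)$ are admissible. For the pendulum lattice, all $\nu E\in(-2,0)\cup(0,\infty)$ are admissible.*

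**Theorem A (transport along any path).** *Let $E$ be admissible. There are $C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$. Let $a_0,a_1,\dots\in\mathbb Z^d$ and $0=t_0<t_1<\cdots$ satisfy*
$$|a_{j+1}-a_j|\le1,\qquad t_{j+1}-t_j\ge C\varepsilon^{-1}\log(1/\varepsilon).$$
*Then (1) has a finite-energy solution, defined for all $t\in\mathbb R$, such that:*

*(a) $|e_{a_j}(t_j)-\nu E|\le C\varepsilon$, and $|e_n(t_j)|\le C\varepsilon$ for $n\ne a_j$;*

*(b) $|z_n(t)|\le(C\varepsilon)^{(|n-a_j|-8)/2}$ whenever $t_j\le t<t_{j+1}$ and $|n-a_j|>8$;*

*(c) the solution lies on the unstable manifold of a breather (a spatially localized periodic orbit) centred at $a_0$.*

For the second theorem, tile $\mathbb Z^d$ by the cells $Q_a=a+\{-1,0,1\}^d$, $a\in3\mathbb Z^d$. Let $\mathcal E_a=\sum_{n\in Q_a}e_n$. For cells with a common face, let $J_{ab}(t)$ be the current from $Q_a$ to $Q_b$, integrated over $[0,t]$. Every solution satisfies
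$$\mathcal E_a(t)=\mathcal E_a(0)-\sum_bJ_{ab}(t),\qquad J_{ab}=-J_{ba},\qquad J_{ab}(0)=0.\tag{2}$$

**Theorem B (conservation of energy is the only constraint).** *Let $E_1<E_2$ be admissible. There are $c,C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$. Let $\mathcal E^*_a,J^*_{ab}$ be any functions on $[0,\infty)$ that satisfy (2) and*
$$\nu\mathcal E_a^*(t)\in[E_1,E_2],\qquad \operatorname{Lip}J^*_{ab}\le c\,\varepsilon/\log(1/\varepsilon).$$
*Then (1) has a bounded solution with*
$$|\mathcal E_a(t)-\mathcal E^*_a(t)|+|J_{ab}(t)-J^*_{ab}(t)|\le C\varepsilon\qquad\text{for all adjacent cells and all }t\ge0.$$

For example, an arbitrary static profile in this range can carry any small divergence-free current forever, even against its gradient.

Currents of bounded solutions are $O(\varepsilon)$, so the speeds in both theorems cannot be improved by more than the logarithm. In finite dimensions, $\varepsilon/\log(1/\varepsilon)$ is the optimal speed found by Berti, Biasco and Bolle [BBB]. Treschev [T] obtained it for generic systems away from strong resonances. Theorem B has no non-resonance assumption.

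As in [KLS, H, GG], the unexcited sites sit near the saddle. We do not treat stable backgrounds, long-range couplings or discrete-time models. In Theorem A the energy passes through an auxiliary site between $t_j$ and $t_{j+1}$.

### Method

Energy moves between two oscillators in quanta of size $\varepsilon$, through intermediate sites that run once around $\gamma$. The use of such an intermediary comes from [KLS]. We add three ingredients.

1. With two intermediaries, the delay between their excursions can absorb any phase difference between the oscillators. Resonances then play no role (§3).
2. We bound the linearized flow down to energy $O(\varepsilon)$ from the separatrix (§4). This lets us stop one oscillator at the saddle while starting another.
3. We realize infinitely many such events simultaneously by a graph transform in $\ell^\infty$ (§5). The gluing follows Lin's method [L].

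## 2. The Melnikov potential

Let $\phi^t$ be the one-site flow. Since $U$ is symmetric and $U(q,0)=0$, on bounded sets we have
$$|\partial_1^iU(q,q')|\le C|q'|,\qquad i=0,1,2.\tag{3}$$
The function $P(\phi^sz)=\int U(q(t;z),\gamma(t-s))\,dt$ is smooth in $s$. By dominated convergence, its $s$-derivatives are bounded and continuous in $z$.

*Proof of Proposition 1.* Along $\gamma$ the potential is the even function
$$P_0(s)=\int V(\gamma(t)-\gamma(t-s))\,dt-2\int V(\gamma(t))\,dt,$$
and
$$P_0''(s)=\int V''(\gamma(t)-\gamma(t-s))\,\dot\gamma(t)\dot\gamma(t-s)\,dt.\tag{4}$$
Thus $P_0'(0)=0$ and $P_0''(0)=V''(0)\int\dot\gamma^2\ne0$. Nondegenerate critical points persist on nearby orbits, which proves the first claim.

For the examples, use two classical facts. The Jacobi functions cn and dn have cosine series with nonnegative coefficients and a positive first harmonic. The functions $\operatorname{sech}$ and $\operatorname{sech}^2$ have positive Fourier transforms.

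For $\phi^4$, we have $U=-qq'$ and $\gamma=\sqrt2\operatorname{sech}t$, and $q$ is a positive multiple of dn or cn with rescaled time. For the pendulum, $\dot\gamma=2\operatorname{sech}t$, the velocity $\dot q$ is such a multiple, and
$$U(q,\gamma)=-(1-\cos q)(1-\cos\gamma)-\sin q\sin\gamma=-\tfrac14(\dot q^2-2\nu E)\dot\gamma^2-\ddot q\,\ddot\gamma .$$
Integrate the last term by parts. In both cases we get $P(\phi^sz)=\text{const}-\sum_{k\ge1}b_k\cos k\omega s$, with $b_k\ge0$ and $b_1>0$. So $s=0$ is a nondegenerate minimum. ∎

We also need the tail of $P_0$. As $t\to\pm\infty$, $\dot\gamma=c_\pm e^{-|t|}(1+O(e^{-|t|}))$ with $c_\pm\neq0$. On $[0,s]$ the integrand of (4) is $e^{-s}\big(c_+c_-V''(0)+O(e^{-t}+e^{t-s})\big)$, and the rest of the integral is $O(e^{-s})$. Hence
$$P_0''(s)=c_+c_-V''(0)\,se^{-s}+O(e^{-s})\qquad(s\to+\infty).\tag{5}$$
In particular $P_0'$ and $P_0''$ tend to zero, and neither vanishes for large $s$.

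### Conventions

Fix an admissible $E_*$ larger than the energies in the theorem being proved, and $E_{\min}>0$ smaller than a third of each of them. If $X=\mathbb R$, modify $W$ and $V$ to be constant outside a large interval. The solutions we construct never reach the modified region.

Put $W_\varepsilon=W+2d\varepsilon V$ and $h(q,p)=\nu(p^2/2+W_\varepsilon(q))$. Then (1) reads
$$\ddot q_n+W_\varepsilon'(q_n)=\varepsilon f_n,\qquad f_n=-\sum_{m\sim n}\partial_1U(q_n,q_m),\qquad \frac d{dt}h(z_n)=\nu\varepsilon p_nf_n.\tag{6}$$

From now on $\phi^t$, $\gamma$, $\mathcal O_E\subset\{h=E\}$ and $P$ refer to $W_\varepsilon$. They depend continuously on $\varepsilon$. The vector field of $\phi^t$ is $Y=(p,-W_\varepsilon'(q))$, and the saddle has exponent $\lambda=1+O(\varepsilon)$. Choose the time origin on $\gamma$ so that $\dot\gamma(0)\ne0$. On the annulus filled by the $\mathcal O_E$, up to energies slightly above $E_*$, we have $|Y|^2\ge c\,h$.

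Constants $c,C$ are independent of $\varepsilon$. All estimates, including the $o(1)$ terms as $\varepsilon\to0$, are uniform in the sites, paths and data involved.

Define
$$\mu(z)=\nu\frac d{ds}P(\phi^sz)\Big|_{s=0}=\nu\int\partial_1U(q,\gamma)\,\dot q\,dt=-\nu\int\partial_2U(q,\gamma)\,\dot\gamma\,dt,\tag{7}$$
where $q=q(t;z)$. Let $\mu_0(s)=\mu(\gamma(s),\dot\gamma(s))$; this is an odd function. By (6), a site moving along $\gamma(t-\tau)$ takes, to first order, the amount $\varepsilon\mu(\hat z(\tau))$ of $h$ from a neighbour moving along an orbit $\hat z$ of $\phi^t$.

By admissibility and compactness there are $c_0,\beta>0$ with the following property. For each $E\in[0,E_*]$, where $\mathcal O_0$ means $\gamma$, there are a point $Z_E\in\mathcal O_E$ with $|Z_E|\ge c_0$ and a function $\theta_E$ on $[-\beta,\beta]$ such that
$$\mu(\phi^{\theta_E(u)}Z_E)=u,\qquad\theta_E(0)=0,\qquad|\theta_E'|\le1/c_0 .$$
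We take $Z_0=(\gamma(0),\dot\gamma(0))$.

Let $T_1$ bound the periods for $E\in[E_{\min},E_*]$. By (5) there are $S,\beta_1>0$ such that, for small $\varepsilon$,
$$\beta_1\le|\mu_0|\le\beta/16,\qquad\beta_1\le|\mu_0'|\le c_0/8\qquad\text{on }I_\pm=\pm[S,S+2T_1].\tag{8}$$

The period of $\mathcal O_E$ is $O(1+|\log E|)$. Put $L=K\log(1/\varepsilon)$, with a constant $K\ge30$ so large that the periods for $E\in[\beta\varepsilon/8,E_*]$ are at most $L/10$. We divide time into **rounds** of length $L$.

## 3. Events to first order

An **event** takes place on a shortest lattice path $n_0,\dots,n_\ell$, with $2\le\ell\le5$. The site $n_0$ follows an orbit $\hat z(t)\in\mathcal O_E$ of $\phi^t$. Each interior site $n_j$ follows $\gamma(t-\tau_j)$. There are three kinds of event.

* In a **transfer**, $n_\ell$ follows an orbit $\hat z'(t)\in\mathcal O_{E'}$. We require $\ell\ge3$ and $\max(E,E')\ge E_{\min}$.
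* In a **creation**, $n_\ell$ leaves the saddle along $\gamma(t-\tau_\ell)$ and starts to oscillate.
* In a **hop**, $n_\ell$ starts in the same way and $n_0$ stops at the saddle. We require $E\le\beta\varepsilon$. We fix a time $\sigma_0\in[0.4L,0.5L]$ at which $\hat z=Z_0+O(\varepsilon)$, and replace $\hat z$ by $\gamma(t-\sigma_0)$.

We call these motions the **profiles** of the sites. The first-order flux from $n_{j-1}$ to $n_j$ is $\varepsilon u_j$, where
$$u_1=\mu(\hat z(\tau_1)),\qquad u_j=\mu_0(\tau_j-\tau_{j-1})\quad(j\ge2).$$
There are two exceptions: $u_\ell=-\mu(\hat z'(\tau_{\ell-1}))$ in a transfer, and $u_1=\mu_0(\tau_1-\sigma_0)$ in a hop.

The interior sites must return to the saddle, so we need $M_j:=u_j-u_{j+1}=0$ for $1\le j<\ell$. In a hop we add the equation $M_0:=E/\varepsilon-u_1=0$. In a creation we add $M_0:=\tau_1-\sigma_1=0$, with $\sigma_1$ chosen below. In each case $M(\tau)=0$ is a square system, and $M$ has uniformly bounded first and second derivatives.

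**Lemma 2.** *Let $E,E'\in[\beta\varepsilon/8,E_*]$. There are nominal times $\sigma_j\in[L/3,2L/3]$, within distance $C$ of each other, such that at $\tau_j=\sigma_j$ we have $M=0$ and $\|(M')^{-1}\|\le C$. The common value $u$ of the $u_j$ is $\beta/2$ in a creation and $E/\varepsilon$ in a hop. In a transfer, $\beta_1\le|u|\le\beta/16$, and the sign of $u$ can be prescribed.*

*Proof.* For a hop take $\sigma_j=\sigma_0+j\theta_0(u)$. For a creation choose $t_*\in[0.4L,0.5L]$ with $\hat z(t_*)=Z_E$, and take $\sigma_j=t_*+\theta_E(u)+(j-1)\theta_0(u)$. In both cases $M'$ is triangular, with diagonal entries bounded away from zero.

For a transfer choose the interval $I_\pm$ on which $\mu_0$ has the prescribed sign. Let $t_*$ and $t_*'$ be times at which $\hat z=Z_E$ and $\hat z'=Z_{E'}$ respectively. For $s\in I_\pm$ put $u=\mu_0(s)$ and
$$\sigma_1=t_*+\theta_E(u),\qquad\sigma_j=\sigma_1+s+(j-2)\theta_0(u)\quad(2\le j<\ell).$$
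Then $u_1=\dots=u_{\ell-1}=u$. We also have $u_\ell=u$ provided that
$$t_*'-t_*=g(s):=s+\theta_E(u)+(\ell-3)\theta_0(u)-\theta_{E'}(-u).$$
By (8), $|g'-1|\le\frac12$, so $g(I_\pm)$ is an interval of length at least $T_1$. Choose the passage time of the oscillator of lower energy in $[0.4L,0.5L]$. The other oscillator has period at most $T_1$, so one of its passage times gives $t_*'-t_*\in g(I_\pm)$.

It remains to invert $M'$. We have $\delta u_j=k_j(\delta\tau_j-\delta\tau_{j-1})$, with $\delta\tau_0=\delta\tau_\ell=0$. Here $\beta_1\le|k_2|\le c_0/8$, and $|k_j|\ge c_0$ for $j\ne2$. Hence $\sum\delta u_j/k_j=0$ and $|\sum1/k_j|\ge4/c_0$. Since $\delta u_j=\delta u_1+O(|\delta M|)$, it follows that every $\delta u_j$, and then every $\delta\tau_j$, is $O(|\delta M|)$. ∎

## 4. A single forced site

In this section the positions of the neighbours are given continuous functions. Then (6) is a scalar equation with force $f(t,q)$. We call a solution of its initial value problem a **free arc**.

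**Lemma 3.** *Let $z$ be a free arc on a subinterval of $[0,L]$. Suppose that $c\varepsilon\le|Y(z)|^2\le C$ and $|f|+|\partial_qf|\le r(t)$, where $r\le C$ and $\int r\le C$. Then the propagator $\Phi$ of the linearized equation satisfies*
$$\varepsilon\|\Phi(t,s)\|\le\min\big(e^{C\sqrt L},\ \varepsilon^{2\kappa}e^{(t-s)/4}\big),\qquad s\le t.$$
*Here $\kappa\in(0,\frac1{12}]$ depends only on $W$.*

*Proof.* A linearized solution $\zeta$ and the vector $Y=Y(z(t))$ satisfy
$$\dot\zeta=DY\,\zeta+O(\varepsilon r|\zeta|),\qquad\dot Y=DY\,Y+O(\varepsilon r).\tag{9}$$
Write $\zeta=\alpha_1Y+\zeta^\perp$ with $\zeta^\perp\perp Y$. Put $\alpha_2=\varepsilon^{-1}\det(Y,\zeta)$ and $|\alpha|=|\alpha_1|+|\alpha_2|$. Then $|Y||\zeta^\perp|=\varepsilon|\alpha_2|$ and $c\varepsilon|\alpha|\le|\zeta|\le C|\alpha|$.

Since $DY$ is traceless, $|\dot\alpha_2|\le Cr|\alpha|$. Moreover
$$\dot\alpha_1Y=DY\zeta^\perp-\dot\zeta^\perp+O(\varepsilon r|\alpha|).$$
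Take the scalar product with $Y$, and use $\langle\dot\zeta^\perp,Y\rangle=-\langle\zeta^\perp,\dot Y\rangle$ and $|\dot Y|\le C|Y|$. This gives $|\dot\alpha_1|\le C|\alpha_2|+Cr|\alpha|$.

Therefore $N=L^{-1/2}|\alpha_1|+|\alpha_2|$ satisfies $\dot N\le C(L^{-1/2}+L^{1/2}r)N$. This proves the first bound.

We also have $\|\Phi(t,s)\|\le e^{C_*(t-s)}$, for a constant $C_*\ge1$ that depends only on $W$. Put $\kappa=1/(12C_*)$ and take the geometric mean of the two bounds, with weights $1-3\kappa$ and $3\kappa$. Since $e^{C\sqrt L}\le\varepsilon^{-\kappa}$ for small $\varepsilon$, the second bound follows. ∎

Near the saddle put $x=p+\lambda q$ and $y=p-\lambda q$, so that
$$\dot x=\lambda x+\varepsilon f+O(q^2),\qquad\dot y=-\lambda y+\varepsilon f+O(q^2).\tag{10}$$
Let $C_0=1+2\sup|f|$, the supremum being over all configurations.

Let $\sigma\in[L/3,2L/3]$ and $|\tau-\sigma|\le\rho$, where $\rho$ is a small constant with $\dot\gamma\neq0$ on $[-\rho,\rho]$. We consider two situations:

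* $I=[0,L]$ and $\bar q=0$;
* $I=[0,\sigma]$ or $I=[\sigma,L]$, and $\bar q(t)=\gamma(t-\tau)$.

A **pinned arc** is a solution $q=\bar q+v$ on $I$ with $v=O(\varepsilon)$ that satisfies, at the two ends of $I$, the applicable conditions among
$$y(0)=y^-,\qquad v(\sigma)=0,\qquad x(L)=x^+ .$$
Below, $\delta$ denotes a derivative with respect to the data.

**Lemma 4.** *If $|y^-|,|x^+|\le C_0\varepsilon$, there is a unique pinned arc. It satisfies $|v|+|\dot v|\le C_1\varepsilon$ and depends smoothly on the data. The constant $C_1$ is independent of the motion of the neighbours.*

*Suppose that $|\delta y^-|\le\Delta$, $|\delta x^+|\le\Delta e^{L/2}$ and $|\delta\tau|\le\Theta e^{\sigma/2}$, and that $|\delta q_m(t)|\le\Theta e^{t/2}$ for the neighbours, where $\Delta\le\Theta$. Then*
$$|\delta v|+|\delta\dot v|\le C\big(e^{-\lambda t}|\delta y^-|+e^{-\lambda(L-t)}|\delta x^+|+\varepsilon\Theta e^{t/2}\big)\le C(\Delta+\varepsilon\Theta)e^{t/2}.\tag{11}$$
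*With the sign $+$ for $I=[0,\sigma]$ and $-$ for $I=[\sigma,L]$,*
$$\pm\varepsilon^{-1}h(z(\sigma))=\nu\int_I\dot{\bar q}f\,dt+\mathcal R,\qquad\mathcal R=O(\varepsilon),\quad|\delta\mathcal R|\le C(\Delta+\varepsilon\Theta)e^{\sigma/2}.\tag{12}$$

*Proof.* The equation for $v$ is
$$\ddot v+W_\varepsilon''(\bar q)v=F,\qquad F=\varepsilon f+O(v^2).$$
We first solve the linear problem on $[\sigma,L]$. The case $[0,\sigma]$ is symmetric, and the case $[0,L]$ has constant coefficients.

One homogeneous solution is $\psi=\dot{\bar q}=O(e^{-\lambda(t-\sigma)})$. Let $\chi$ be the homogeneous solution with $\chi(\sigma)=0$ and $\psi\dot\chi-\dot\psi\chi=1$. Since $W_\varepsilon''(\bar q)+\lambda^2$ is integrable, $\chi$ and $\dot\chi$ are $O(e^{\lambda(t-\sigma)})$.

Write $x[w]=(\dot w+\lambda w)(L)$. We have $x[\psi]=O(e^{-2\lambda(L-\sigma)})$, so the Wronskian identity forces $|x[\chi]|\ge ce^{\lambda(L-\sigma)}$. The Green function is built from $\chi$ and $\psi-\chi\,x[\psi]/x[\chi]$. It and its $t$-derivative are therefore $O(e^{-\lambda|t-s|})$. Hence
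$$|v(t)|+|\dot v(t)|\le Ce^{-\lambda(L-t)}|x[v]|+C\int_Ie^{-\lambda|t-s|}|F(s)|\,ds.$$
Existence, uniqueness and smoothness follow by contraction.

The variation $\delta v$ solves the same linear problem with right side $O(\varepsilon)(|\delta v|+|\delta\bar q|+\sum|\delta q_m|)$, and $|\delta\bar q|\le C\Theta e^{t/2}$. Its boundary value is $\delta x^++O(e^{-\lambda(L-\sigma)}|\delta\tau|)$. The linear estimate first gives $|\delta v|\le C\Theta e^{t/2}$, and then gives (11).

For (12), note that $h(z(\sigma))=\nu(\psi\dot v+\dot v^2/2)(\sigma)$. Integrate the identity $\frac d{dt}(\psi\dot v-\dot\psi v)=\psi F$ over $I$. Up to signs, $\varepsilon\mathcal R$ is the sum of $\dot v(\sigma)^2/2$, an integral $\int\psi\,O(v^2)$, and the value of $\psi\dot v-\dot\psi v$ at the far end of $I$. Both bounds on $\mathcal R$ follow from $|v|+|\dot v|\le C_1\varepsilon$, from (11), and from $e^{-(\lambda-1/2)L/3}\le\varepsilon$. ∎

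## 5. Realizing infinitely many events in one round

Let $A\subset\mathbb Z^d$ be a set of pairwise non-adjacent sites. A **disk with active set $A$** is the graph of a map
$$G:\ (x_n)_{n\notin A}\longmapsto\big((y_n)_{n\notin A},(z_a)_{a\in A}\big),\qquad|x|_\infty\le C_0\varepsilon,$$
with $|y|_\infty\le C_0\varepsilon$ and $\operatorname{Lip}G\le\varepsilon^\kappa$ in the sup norms. Its **centre** is the point with $x=0$. We require that at the centre each active site is at a point $z_a^0$ of some $\mathcal O_{E_a}$. We call the numbers $E_a$ the **energies** of the disk.

A **programme** is a family of events, possibly empty or infinite, with the following properties.

* Each path begins in $A$. It ends in $A$ if and only if the event is a transfer.
* Each path is at distance at least $2$ from the other paths, and from all active sites other than its own endpoints.
* The nominal times are those of Lemma 2 for the orbits $\phi^tz^0_a$.

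Let $A'$ be the active set after the events. The **predicted energies** $E_a'$ are obtained by moving $\varepsilon u$ from $n_0$ to $n_\ell$ in each event. Interior sites of the paths are called **flipping**. Sites that lie neither in $A$ nor on a path are called **resting**. For each event we write $\sigma$ for $\sigma_1$.

**Proposition 5.** *Let $\mathcal D$ be a disk with a programme, and suppose that $E_a$ ($a\in A$) and $E'_a$ ($a\in A'$) lie in $[\beta\varepsilon/8,E_*]$. Then there is a disk $\mathcal D'$, with active set $A'$ and energies $E_a'+o(\varepsilon)$, such that the solutions of (1) with $z(L)\in\mathcal D'$ have the following properties on $[0,L]$.*

*(i) $z(0)\in\mathcal D$.*

*(ii) At resting sites $|z_n|\le C\varepsilon$, and at flipping sites $|z_n|\le C(\varepsilon+e^{-\lambda|t-\sigma|})$. At every site $h(z_n)$ varies by $O(\varepsilon)$.*

*(iii) Any two of these solutions satisfy*
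$$|z(t)-z'(t)|_\infty\le Ce^{(t-L)/2}|x(L)-x'(L)|_\infty,\qquad|x(0)-x'(0)|_\infty\le e^{-L/2}|x(L)-x'(L)|_\infty .$$

*Proof.* We solve a boundary value problem with data
$$\xi=\big((y_n^-)_{n\notin A},\,(z_a^-)_{a\in A},\,(x_n^+)_{n\notin A'}\big),\qquad|y_n^-|,|x_n^+|\le C_0\varepsilon,\quad|z_a^--z_a^0|\le C_0\varepsilon^{1+\kappa}.$$
Call $n_0$ in a hop **stopping**, and $n_\ell$ in a hop or creation **starting**. Call the remaining active sites **running**. Each flipping or starting site has a parameter $\tau_n$, with $|\tau_n-\sigma_n|\le\rho$. We build the trajectories as follows.

| Site | Trajectory |
|---|---|
| resting | pinned arc on $[0,L]$ |
| flipping | pinned arcs on $[0,\sigma_n]$ and $[\sigma_n,L]$, both with parameter $\tau_n$ |
| running | free arc from $z_n^-$ |
| starting | pinned arc on $[0,\sigma_n]$ with parameter $\tau_n$, continued as a free arc |
| stopping | free arc from $z_n^-$ on $[0,\sigma_n]$, then a pinned arc whose parameter $\tau_n^\circ$ makes $q_n$ continuous |

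The velocity may jump at $\sigma_n$ for flipping and stopping sites. We will choose $\tau$ to remove these jumps.

**Step 1: the free arcs.** Call resting and flipping sites *passive*. Suppose for now that they move as $q_n=\bar q_n+v_n$, where the $v_n$ are arbitrary continuous functions with $|v_n|\le2C_1\varepsilon$.

Every other site has only passive neighbours, and at most one of them flips. By (3) its force satisfies
$$|f|+|\partial_qf|\le r(t):=C(\varepsilon+e^{-\lambda|t-\sigma|}).$$
If the site is in no event, the second term is absent. Then $h$ changes by $O(\varepsilon^2L)$, and Lemma 3 applies. We now check that it also applies to the free arcs in an event. Fix a large constant $R$ such that $h$ changes by less than $\beta\varepsilon/32$ along any free arc in $[0,\sigma-R]$ or $[\sigma+R,L]$.

Consider a running or stopping site. For $s\in[0,1]$ take the solution with force $sf$ and initial value $z^0+s(z^--z^0)$. On $[0,\sigma-R]$ all these solutions have $h\ge\beta\varepsilon/16$, so Lemma 3 applies to them. Differentiate in $s$. Use the first bound of Lemma 3 for the initial value and the $O(\varepsilon)$ part of $r$, and the second bound for the rest. This gives
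$$|z(\sigma-R)-\phi^{\sigma-R}z^0|\le Ce^{C\sqrt L}(\varepsilon^\kappa+\varepsilon L)+C\varepsilon^{2\kappa}=o(1).$$
Gronwall's inequality extends this to any bounded neighbourhood of $\sigma$. In particular, $\tau_n^\circ=\sigma_n+o(1)$ is well defined at a stopping site. Lemma 4 and Gronwall's inequality handle the other sites of the event. Thus:

$(*)$ *On every fixed bounded neighbourhood of $\sigma$, each site of the event is $o(1)$-close to its profile.*

So $|Y|\ge c$ on $[\sigma-R,\sigma+R]$. By (6), (7), $(*)$ and the bound $r$, running and starting sites end with
$$h(z_a(L))=E_a'+O\big(\varepsilon\sup_n|\tau_n-\sigma_n|\big)+o(\varepsilon).\tag{13}$$
For small $\rho$ they therefore have $h\ge\beta\varepsilon/16$ on $[\sigma+R,L]$, and lie in the annulus there. Hence Lemma 3 applies to every free arc.

**Step 2: broken solutions.** We use the norms
$$\|v\|=\sup_{n,t}e^{-t/2}|v_n(t)|,\qquad|\delta\tau|_*=\sup_ne^{-\sigma/2}|\delta\tau_n|,$$
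$$|\delta\xi|_*=\max\big(|\delta y^-|_\infty,\ \varepsilon^{-1}|\delta z^-|_\infty,\ e^{-L/2}|\delta x^+|_\infty\big),$$
where $\sigma$ belongs to the event that contains $n$. For fixed $\varepsilon$ these are equivalent to the sup norms. Each arc depends smoothly on boundedly many inputs, uniformly in the site, so the resulting maps are $C^1$.

Put $\Theta=|\delta\xi|_*+|\delta\tau|_*+\|\delta v\|$, and set $\delta\tau_n=0$ unless $n$ flips or starts. Passive sites satisfy $\|\delta q_n\|\le C\Theta$. We claim that on free arcs
$$\delta z_n(t)=-Y(z_n(t))\,\delta\tau_n+O(\varepsilon^{2\kappa}\Theta e^{t/2}).\tag{14}$$
By (9), the vector $\delta z_n+Y(z_n)\delta\tau_n$ solves the linearized equation with an inhomogeneity $O(\varepsilon\Theta e^{t/2})$. At the initial time $s$ of the arc it is $O(\varepsilon\Theta e^{s/2})$. This follows from the definition of $|\delta\xi|_*$ if $s=0$, and from the first inequality in (11) at a starting site. Duhamel's formula and the second bound of Lemma 3 now give (14).

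In particular $\delta\tau_n^\circ=O(\varepsilon^{2\kappa}\Theta e^{\sigma/2})$ at stopping sites. Together with (11), this shows that $\|\delta q_n\|\le C\Theta$ at all sites.

Now recompute the passive sites by Lemma 4, using these trajectories for their neighbours. The new functions $v^{\rm new}$ are bounded by $C_1\varepsilon$, and
$$\|\delta v^{\rm new}\|\le C|\delta\xi|_*+C\varepsilon\Theta.$$
So $v\mapsto v^{\rm new}$ is a contraction. Its fixed point solves (1), apart from the velocity jumps. At the fixed point, $\Theta\le C(|\delta\xi|_*+|\delta\tau|_*)$.

Let $\tilde z_n=(\tilde q_n,\tilde p_n)$ equal $(\bar q_n,\dot{\bar q}_n)$ on pinned arcs and $z_n$ on free arcs. By (11) and (14), both $\delta z_n$ and $\delta\tilde z_n$ equal
$$-Y(\tilde z_n)\,\delta\tau_n+O(\eta e^{t/2}),\qquad\eta=|\delta\xi|_*+\varepsilon^{2\kappa}|\delta\tau|_*.\tag{15}$$
For $\delta\tilde z_n$ the error vanishes at flipping sites. On the pinned arc of a stopping site it is $O(\eta e^{\sigma/2}e^{-\lambda(t-\sigma)})$.

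**Step 3: the jumps.** At flipping and stopping sites put
$$D_n=\varepsilon^{-1}\big[h(z_n(\sigma_n-))-h(z_n(\sigma_n+))\big].$$
The two velocities at $\sigma_n$ have the same sign, so the jump vanishes exactly when $D_n=0$. For each creation, add the component $\tau_1-\sigma_1$ to $D$. By (6) and (12),
$$D_n=\varepsilon^{-1}h(z_n^-)\,\mathbf 1_{n\text{ stopping}}-\nu\sum_{m\sim n}\int_0^L\tilde p_n\,\partial_1U(q_n,q_m)\,dt+\mathcal R_n.\tag{16}$$

Resting neighbours contribute $O(\varepsilon L)$. The other integrands are $O(e^{-\lambda|t-\sigma|}+\varepsilon)$. By $(*)$ we may replace the trajectories by their profiles, at a cost of $o(1)$. By (7) the result is the function $M$ of §3, so
$$D=M(\tau)+o(1).\tag{17}$$

Now differentiate (16) and insert (15). The error terms in the integrand are $O(\eta e^{t/2})$ for $t\le\sigma_n$. For $t\ge\sigma_n$ they are $O(\eta e^{t/2}e^{-\lambda(t-\sigma)})$, because the site $n$ is then pinned. Their integral is $O(\eta e^{\sigma/2})$. The variations of the first and last terms of (16) obey the same bound.

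The main terms are linear in $\delta\tau_n$ and $\delta\tau_m$. Their coefficients are integrals with integrands $O(e^{-\lambda|t-\sigma|})$; if $n$ is stopping, this decay comes from its flipping neighbour. By $(*)$ the coefficients differ by $o(1)$ from the same integrals along the profiles, which are the entries of $M'(\tau)$. Using the same weights for $D$ as for $\tau$, we obtain
$$|\delta D-M'(\tau)\delta\tau|_*\le o(1)|\delta\tau|_*+C|\delta\xi|_*.\tag{18}$$

Let $B$ be the block-diagonal operator $M'$ at the nominal times. By Lemma 2, $B^{-1}$ is uniformly bounded in both the sup norm and the weighted norm. Fix $\rho$ small. By (17), the map $\tau\mapsto\tau-B^{-1}D$ sends the box $\sup|\tau_n-\sigma_n|\le\rho$ into the box of radius $C\rho^2+o(1)$. By (18), it has Lipschitz constant $C\rho+o(1)$ for $|\cdot|_*$.

Its fixed point gives a true solution of (1). This solution satisfies $\tau_n-\sigma_n=o(1)$ by (17), and $|\delta\tau|_*\le C|\delta\xi|_*$ by (18). From (14), (15) and $\sigma\le2L/3$ we get
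$$|\delta z(t)|_\infty\le Ce^{t/2}|\delta\xi|_*,\qquad|\delta z_a(L)|\le C\varepsilon^{2\kappa}e^{L/2}|\delta\xi|_*\quad(a\in A').\tag{19}$$

**Step 4: the new disk.** Sites outside $A$ are $O(\varepsilon)$ on $[0,L/6]$, and sites outside $A'$ are $O(\varepsilon)$ on $[5L/6,L]$. Integrate (10) for $x$ backwards over the first interval, and for $y$ forwards over the second. This gives $|x(0)|_\infty,|y(L)|_\infty\le C_0\varepsilon$. Together with (19), it also gives
$$|\delta x(0)|_\infty\le C\varepsilon|\delta\xi|_*,\qquad|\delta y(L)|_\infty\le C\varepsilon e^{L/2}|\delta\xi|_*.\tag{20}$$
The set of data is convex, so (19) and (20) also hold for finite differences.

Given $x^+$, take $\xi=(G(x),x^+)$. The map $x\mapsto x(0)$ preserves the ball of radius $C_0\varepsilon$. By (20) its Lipschitz constant is at most $C\varepsilon\cdot\varepsilon^{\kappa-1}=C\varepsilon^\kappa$. Its fixed point gives a solution that starts on $\mathcal D$. For two values of $x^+$, the differences satisfy
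$$|\delta\xi|_*\le\max\big(C\varepsilon^\kappa|\delta\xi|_*,\ e^{-L/2}|\delta x^+|_\infty\big),$$
and hence $|\delta\xi|_*=e^{-L/2}|\delta x^+|_\infty$.

By (19) and (20), the final states form a graph $\mathcal D'$ over $x^+$ with Lipschitz constant $C\varepsilon^{2\kappa}\le\varepsilon^\kappa$, and (iii) holds. The energies of $\mathcal D'$ are given by (13). Property (ii) follows from Lemma 4 and the bound $r$. ∎

When Proposition 5 is applied repeatedly, we call the solution that ends at the centre of the latest disk the **central solution**. By (i) it passes through all the earlier disks.

## 6. Proof of Theorem B

Take $A=3\mathbb Z^d$. Start from a disk on which $G$ is constant, with $y=0$ and $E_a=\nu\mathcal E_a^*(0)$. On any disk with this active set,
$$\nu\mathcal E_a=h(z_a)+O(\varepsilon^2)=E_a+o(\varepsilon).\tag{21}$$

Split the pairs of adjacent cells into $2d$ matchings, by direction and parity. Use the matchings in cyclic order, one per round. For each pair $a,b$ of the current matching, perform a transfer along the segment of length $3$ from $a$ to $b$. These transfers form a programme.

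A bond that crosses an unused face joins two resting sites, so it carries a current $O(\varepsilon^3)$. In one round, $J$ therefore changes by $O(\varepsilon^3L)$ on unused faces. By (2) and (21), $J_{ab}$ changes by $\nu\varepsilon u+o(\varepsilon)$ on a used face.

After $k$ rounds, define the *error* of a face as $J_{ab}(kL)-J^*_{ab}(kL)$, computed along the central solution. By (iii), the next central solution differs from the current one by $O(\varepsilon e^{(t-kL)/2})$ on $[0,kL]$. Passing to it changes $J_{ab}(kL)$ by only $O(\varepsilon^2)$.

In each transfer, give $\nu u$ the sign opposite to the current error of the face. Put $c=\beta_1/(8dK)$, so that $J^*_{ab}$ changes by at most $\beta_1\varepsilon/4$ in $2d$ rounds. Between two successive uses of a face, its error receives a correction of the opposite sign and of size $\varepsilon|u|\in[\beta_1\varepsilon,\beta\varepsilon/16]$. All other changes total at most $\beta_1\varepsilon/2$. So the error is at most $\beta\varepsilon$ in absolute value whenever the face is about to be used, and at most $2\beta\varepsilon$ after every round.

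By (2) and (21), the energies of the $k$-th disk are $\nu\mathcal E^*_a(kL)+O(\varepsilon)$. They stay in a compact subinterval of $(E_{\min},E_*)$, so the construction continues forever.

Within a round, $J_{ab}$ varies by $O(\varepsilon)$ by (ii). Hence the $k$-th central solution satisfies the estimate of the theorem on all of $[0,kL]$. The central solutions and their time derivatives are uniformly bounded. By the Arzelà–Ascoli theorem, a subsequence converges at every site, locally uniformly in time. The limit is the required solution. ∎

## 7. Proof of Theorem A

**The programme.** Let $\mathbf e$ be the first basis vector and $N$ a large integer. At time $-NL$ take a disk with $A=\{a_0\}$, constant $G$, $y=0$ and energy $E$. Use the empty programme until time $-L$. In the round $[-L,0]$ create an oscillator at $a_0+4\mathbf e$.

From then on there are two active sites. We show below that on every disk
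$$\sum_{a\in A}E_a=E+O(\varepsilon^2).\tag{22}$$

To *drain* an active site $b$, perform one transfer per round between the two active sites, choosing its sign so as to move $E_b$ towards $\beta\varepsilon/2$. After $O(1/\varepsilon)$ rounds we have $|E_b-\beta\varepsilon/2|\le\beta\varepsilon/8$, and further draining preserves this bound.

Starting with the first round that begins at or after $t_j$, do the following.

1. Drain $a_j$.
2. Hop from $a_j$ to $a_j-3\mathbf e$, and from there to $a_{j+1}$.
3. Drain $a_j+4\mathbf e$.
4. Hop from $a_j+4\mathbf e$ to $a_j+7\mathbf e$, and from there to $a_{j+1}+4\mathbf e$.
5. Keep draining $a_{j+1}+4\mathbf e$ until time $t_{j+1}$ has been reached.

The transfers have length $3$, $4$ or $5$. The hops have length $2$, $3$ or $4$, and stay at distance at least $3$ from the other active site.

A hop changes the small energy by $o(\varepsilon)$. In a transfer, a site loses energy only when it has at least $\beta\varepsilon/2$. Together with (22), this verifies the hypotheses of Lemma 2 and Proposition 5 in every round. Steps 1–4 take time $O(L/\varepsilon)$, so they finish before $t_{j+1}$.

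**Localization.** Let $a(t)=a_j$ on $[t_j,t_{j+1})$, and $a(t)=a_0$ for $t<0$. At time $t$, all sites with $|n-a(t)|>8$ are resting. Along a central solution put
$$w_k=\sup\{|z_n(t)|:\ |n-a(t)|\ge k\}.$$
Then $w_9\le C\varepsilon$.

Suppose that $k\ge9$ and $|n-a(t)|\ge k+2$. For $|t'-t|\le L$, the site $n$ and its neighbours are at distance at least $k$ from $a(t')$. By (3), the perturbing terms in (10) are $O(\varepsilon w_k)$ at these times.

Integrate $x_n$ backwards from $t+L$ and $y_n$ forwards from $t-L$. If one of these times lies outside the interval of construction, use instead $x_n=0$ at the final time or $y_n=0$ at the initial time. We obtain
$$w_{k+2}\le C(e^{-\lambda L}+\varepsilon)w_k\le C\varepsilon w_k.$$
Hence
$$w_k\le(C\varepsilon)^{1+\lfloor(k-9)/2\rfloor},\qquad k\ge9.\tag{23}$$

The total energy
$$\sum_ne_n=\nu\sum_nh(z_n)+\varepsilon\sum_{\text{bonds}}U(q_n,q_m)$$
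therefore converges, and it is conserved along the central solution. By (3) and (23), it equals $\nu\sum_{a\in A}E_a+O(\varepsilon^2)$ at both the initial and the final time. This proves (22) for each new disk, with a constant independent of the number of rounds, and closes the induction.

**Proof of (a) and (b).** At time $t_j$, the active site other than $a_j$ has energy $O(\varepsilon)$. Also $e_n=\nu h(z_n)+O(\varepsilon)$. So (22) and Proposition 5(ii) give (a) along the central solutions, and (23) gives (b). Take the central solutions on $[-NL,NL]$, and pass to a subsequential limit as $N\to\infty$. The limit is defined on $\mathbb R$ and satisfies (a), (b) and (23).

**Proof of (c).** For $t\le-L$, the site $a_0$ is $O(\varepsilon)$-close to $\mathcal O_E$, and $\mathbf w=(x_n,y_n)_{n\ne a_0}$ is $O(\varepsilon)$ in $\ell^2$. Use energy–angle coordinates $(h,\vartheta)$ at $a_0$. On the level set of the total energy, $h$ is a smooth function of $(\vartheta,\mathbf w)$. With $\vartheta$ as time, the equations become
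$$d\mathbf w/d\vartheta=\Lambda\mathbf w+\mathcal N(\vartheta,\mathbf w).$$
Here $\Lambda$ is a constant diagonal operator whose entries are real and bounded away from zero, and $\mathcal N$ is periodic in $\vartheta$. On the ball $\|\mathbf w\|_2\le\sqrt\varepsilon$, the term $\mathcal N$ has size $O(\varepsilon)$ and Lipschitz constant $O(\sqrt\varepsilon)$.

By the Lyapunov–Perron contraction, exactly one solution stays in this ball for all $\vartheta$. By uniqueness it is periodic, so it is a breather. Moreover, every solution that stays in the ball as $\vartheta\to-\infty$ converges to it exponentially. Our solution therefore lies on its unstable manifold. ∎
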